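\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}

\newcommand{\com}{\mathbb{C}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\M}{\overline{M}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\ob}{\bar{\omega}}
\newcommand{\ep}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\bpf}{\noindent {\em Proof.} }
\newcommand{\epf}{\qed \vspace{10pt}}

\begin{document}
\title{Hodge integrals and quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{\bf Introduction}

Let $X$ be a nonsingular projective variety of dimension $d$ over $\com$. The stack $\M_{g,n}(X,\beta)$ of stable maps carries a virtual class, evaluation maps $\mathrm{ev}_i$, cotangent line classes $\psi_i$, and the Chern classes $\lambda_j$ of the Hodge bundle. Faber and Pandharipande [FP] reduced all Hodge integrals of $X$ to the descendent invariants of $X$ in all genera. We study here the Hodge integrals which contain the two top $\lambda$ classes:
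\begin{equation}\label{int}
\int_{[\M_{g,n}(X,\beta)]^{vir}} \lambda_g\lambda_{g-1}\prod_j\lambda_j^{b_j}\prod_{i=1}^n\psi_i^{k_i}\,\mathrm{ev}_i^*(v_i),
\qquad g\ge2,\quad v_i\in H^{ev}(X).
\end{equation}
The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\M_g$ and defines the socle evaluation of the tautological ring of $M_g$. The integrals (\ref{int}) are therefore the intersection numbers of Gromov-Witten classes on the moduli space of nonsingular curves.

Two cases are understood. First, if $X$ is a point, the answer is Faber's formula
\begin{equation}\label{faber}
\int_{\M_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\lambda_g\lambda_{g-1}
=\frac{(2g+n-3)!\,|B_{2g}|}{2^{2g-1}(2g)!\,\prod_i(2k_i-1)!!},
\end{equation}
where $k_i>0$ and $\sum k_i=g-2+n$. It was conjectured in [F] and proven by combining [GeP] with [Gi]. Other proofs appear in [LX], [BS], [BSS]. Second, if the quantum cohomology of $X$ is semisimple, the Givental-Teleman theorem [Gi], [T] recovers all higher genus invariants from genus $0$.

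Semisimplicity is a strong restriction. It fails whenever $X$ has a nonzero Hodge number off the diagonal [HMT]. Teleman's argument inverts the handle element, which is nilpotent on every nonreduced factor of quantum cohomology. A proof of the Virasoro constraints for all $X$ has been announced [LW], but the reconstruction from these constraints in [DZ] also requires semisimplicity. Our first result makes no assumption on $X$.

\begin{tm}\label{recon}
For every nonsingular projective variety $X$, the Hodge integrals {\em (\ref{int})} in all genera are determined by the genus $0$ Gromov-Witten invariants of $X$, the graded ring $H^{ev}(X)$ with its pairing, and $c_1(X)$.
\end{tm}

The reconstruction is given by a closed formula. Let $\gamma_0=1,\gamma_1,\ldots$ be a basis of $H^{ev}(X,\com)$ with $\gamma_a\in H^{2d_a}$. Let $\gamma^a$ be the dual basis for the Poincar\'e pairing $(\ ,\ )$. Let $R$ be the ring of formal series in variables $t_j^a$ and $q^\beta$, where $\beta$ runs over effective classes modulo torsion. Let $K$ be the algebraic closure of the fraction field of $R$, and put $H=H^{ev}(X,\com)\otimes K$.

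The symbol $\tau_j(\gamma)$ at the $i^{th}$ marking stands for $\psi_i^j\,\mathrm{ev}_i^*(\gamma)$. With $t=\sum t^a_j\tau_j(\gamma_a)$, define
$$F_g=\sum_{\beta,n}\frac{q^\beta}{n!}\int_{[\M_{g,n}(X,\beta)]^{vir}}\lambda_g\lambda_{g-1}\,t^n .$$
The derivatives of the genus $0$ descendent potential are denoted by $\lla\ \cdots\ \rra$.

Consider the sums $f=\sum f^a_j\tau_j(\gamma_a)$ with $f^a_j\in R$ in which each monomial occurs in only finitely many coefficients. Let $\XX$ be their $K$-linear span. Elements of $\XX$ will be called {\em fields}. A field $f$ defines a derivation $\partial_f=\sum f_j^a\,\partial/\partial t^a_j$ of $K$. We view $H\subset\XX$ via $\tau_0$. Following [L], define
$$f\circ v=\sum_a\lla f,v,\gamma_a\rra\gamma^a,\qquad
Tf=\tau_+(f)-\sum_a\lla f,\gamma_a\rra\gamma^a,$$
where $\tau_+$ raises the index $j$ by $1$. The string and Euler fields are
\begin{align*}
\cS&=\tau_0(1)-\sum t^a_{j+1}\tau_j(\gamma_a),\\
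\cE&=\tau_0(c_1(X))+\sum(1-j-d_a)t^a_j\tau_j(\gamma_a)-\sum t^a_{j+1}\tau_j(c_1(X)\gamma_a).
\end{align*}

The quantum cohomology algebra $(H,\circ)$ is a product of local algebras with idempotents $e_i$. Let $\alpha_i(f)$ be the eigenvalue of $f\circ$ on the $i^{th}$ factor. A factor is {\em simple} if it has dimension $1$. For each simple factor, there is a unique $K$-linear map
$$Y_i=\sum_{j\ge0} Y_{i,j}z^j:\XX\to K[[z]]$$
satisfying, for all $f\in\XX$,
\begin{gather}
Y_i(Tf)=z\,Y_i(f),\qquad Y_{i,0}(\gamma_a)=\frac{(e_i,\gamma_a)}{\sqrt{(e_i,e_i)}},\label{Y1}\\
z\,\partial_fY_i(\gamma_a)=\alpha_i(f)Y_i(\gamma_a)-Y_i(f\circ\gamma_a),\label{Y2}\\
(\partial_\cE+z\partial_z)Y_i(\gamma_a)=(d_a-d/2)\,Y_i(\gamma_a).\label{Y3}
\end{gather}
This is the usual formal solution of the quantum differential equation [D], [Gi]. Existence and uniqueness will be verified in Section 4. Let
$$y_i(\xi)=\sum_{j\ge0}Y_{i,j}(\cS)\,\frac{\xi^{2j+1}}{(2j+1)!!}.$$
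The choice of the square root affects only the sign of $y_i$. The main result of the paper is the following extension of (\ref{faber}) to all targets.

\begin{tm}\label{main}
For every nonsingular projective variety $X$ and every $g\ge2$,
$$F_g=\frac{|B_{2g}|}{2^{2g}\,g\,(2g-1)(2g-2)}\ \sum_{i\ \mathrm{simple}}\ \operatorname*{Res}_{\xi=0}\ \frac{\xi\,d\xi}{y_i(\xi)^{2g-2}}.$$
\end{tm}

For a point, at $t_0=0$, we have $y=\xi-\sum_j t_j\xi^{2j-1}/(2j-1)!!$, and the residue expands to (\ref{faber}). For $\proj^2$ at $t=0$, the factors are indexed by the roots of $p^3=q$, and $Y(1)=(3p^2)^{-1/2}(1-\frac{z}{9p}+\cdots)$. We find
$$\int_{[\M_{3,0}(\proj^2,1)]^{vir}}\lambda_3\lambda_2=\frac1{40320},$$
in agreement with localization.

In the semisimple case, Theorem 2 also follows from [T] and (\ref{faber}). The new assertion is that the formula holds in general, with no contribution from the other factors. For example, the quantum cohomology of a cubic $3$-fold has two simple factors and one further factor which carries the odd cohomology. The two simple factors alone determine (\ref{int}) in every genus and degree.

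The proof uses the double ramification cycle $\mathrm{DR}_g(1,-1)$ on $\M_{g,2}$. Define operators on the full cohomology of $X$ by
$$(L_gu,v)=\int_{\M_{g,2}}\lambda_g\,\mathrm{DR}_g(1,-1)\,\Omega_{g,2}(u,v),\qquad L(k)=\sum_{g\ge1}2g\,k^{2g}L_g,$$
where $\Omega_{g,2}$ is the Gromov-Witten class at the point $t$ (see Section 1.1). The series $F_{g+1}$ is a multiple of the supertrace of $L_g$.

\begin{tm}\label{spec}
The nonzero eigenvalues of $L(k)$, counted with multiplicity, are in bijection with the simple factors of $H$. The eigenvalue of the $i^{th}$ factor is $k^2/(12(e_i,e_i))+O(k^4)$ and occurs in even cohomology.
\end{tm}

Up to normalization, $kL(k)$ is the dispersion law of the first nontrivial flow of Buryak's double ramification hierarchy [Bu]. Theorem 3 asserts that the dispersion is nilpotent on every factor which is not simple. The proof uses only the formal properties listed in Section 1.1.

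Several ideas are taken from earlier work. Proposition 1 is the relation of [BSSZ] from which Buryak derives the commutativity of his flows. Proposition 2 is the one-vertex case of a relation which stems from work of Oberdieck and Pixton and is used in [BSS] to prove (\ref{faber}); compare [EG]. Obstructing integrability by three-wave and four-wave resonances is the method of Zakharov and Schulman [ZS]. The exceptional role of the cube roots of unity is familiar from the classification of scalar equations [SW]. The additional difficulty here is that the linear part of the hierarchy has Jordan blocks of arbitrary size. It is overcome in Sections 2.3, 3.2, and 3.3.

The results have two limitations. The variety may have odd cohomology, but the insertions in (\ref{int}) must be even. Also, no claim is made about invariants without the factor $\lambda_g\lambda_{g-1}$.

\section{\bf Relations via the theta divisor}

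\subsection{Gromov-Witten classes}
For $2g-2+n>0$ and fields $f_1,\ldots,f_n$, define
$$\Omega_{g,n}(f_1,\ldots,f_n)=\sum_{\beta,m}\frac{q^\beta}{m!}\,\rho_*\big(f_1\cdots f_n\,t^m\cap[\M_{g,n+m}(X,\beta)]^{vir}\big)$$
in $H^*(\M_{g,n})\otimes K$. Here, $\rho$ forgets the map and the last $m$ markings. Odd classes of $X$ may also be used as arguments. Let $\pi:\M_{g,n+1}\to\M_{g,n}$ forget the last marking. The following properties are standard consequences of the axioms of the virtual class [B] and the comparison of cotangent lines [KM].
\begin{enumerate}
\item[(i)] The pull-back of $\Omega$ by a gluing map is obtained by inserting the class of the diagonal of $X$ at the node.
\item[(ii)] $\Omega_{g,n}(Tf_1,f_2,\ldots)=\psi_1\,\Omega_{g,n}(f_1,f_2,\ldots)$.
\item[(iii)] $\pi_*\Omega_{g,n+1}(\gamma_{a_1},\ldots,\gamma_{a_n},f)=\partial_f\,\Omega_{g,n}(\gamma_{a_1},\ldots,\gamma_{a_n})$.
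\item[(iv)] For cohomology classes $v_i$, we have $\Omega_{0,3}(v_1,v_2,\cS)=(v_1,v_2)$ and
$$\Omega_{g,n+1}(v_1,\ldots,v_n,\cS)=\pi^*\Omega_{g,n}(v_1,\ldots,v_n).$$
\end{enumerate}
In (iv), the second term of $\cS$ cancels the corrections to the cotangent lines at the $m$ forgotten markings.

By the definition of $T$, we have $\XX=H\oplus T\XX$. By (ii), $(Tf)\circ v=0$. Hence, the component $e\in H$ of $\cS$ is the unit of $(H,\circ)$. Expanding fields in powers of $T$ and using (ii) and (iv), we obtain
\begin{equation}\label{dil}
\Omega_{g,n+1}(f_1,\ldots,f_n,T^j\cS)=\psi_{n+1}^j\,\pi^*\Omega_{g,n}(f_1,\ldots,f_n)\qquad(j\ge1).
\end{equation}
Let $\cD=T\cS$ be the dilaton field.

\subsection{Commutation relations}
For weights $k=(k_1,\ldots,k_n)$ with sum $0$, let
$$\Theta(k)=\frac12\sum_ik_i^2\psi_i-\frac12\sum_\Delta k_\Delta^2\,[\Delta]\ \in H^2(\M_{g,n}).$$
The second sum is over the divisors of reducible curves, and $k_\Delta$ is the total weight on one side of the node. On the locus of compact type, $\Theta(k)$ is the pull-back of the normalized theta divisor by the Abel-Jacobi map. There, $\Theta(k)^g/g!$ is the double ramification cycle and $\Theta(k)^{g+1}=0$ (see [Ha], [GZ], [JPPZ]). Since $\lambda_g$ vanishes on the complement, $\lambda_g\Theta(k)^{g+1}=0$ on $\M_{g,n}$ identically in $k$. Let
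$$C_g(k)=\lambda_g\,\Theta(k)^g/g!.$$
The class $C_g(k)$ is a homogeneous polynomial of degree $2g$ in $k$. It is compatible with forgetting a marking of weight $0$. As $\Theta$ restricts additively to each $\Delta$, the class $C_g$ restricts to $C_{g_1}\otimes C_{g_2}$, with the balancing weights at the node.

For a field $f$ and $n\ge2$, define a multilinear form
$$V_f(k)(v_1,\ldots,v_n)=\sum_{g\ge0}\int_{\M_{g,n+1}}C_g(0,k)\,\Omega_{g,n+1}(f,v_1,\ldots,v_n).$$
It is an even power series in the weights. The arguments $v_i$ lie in $H$ unless otherwise stated.

Let $I\sqcup J=\{1,\ldots,n\}$ be a splitting into nonempty sets, and let $k_I=\sum_{i\in I}k_i$. Denote by $V^I_f$ the form with the arguments indexed by $I$ and one last argument of weight $-k_I$. The contraction of the last arguments of two forms by $\sum\gamma_a\otimes\gamma^a$ is denoted by $\langle\ ,\ \rangle$.

\begin{pr}\label{comm}
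For all fields $f$ and $h$,
$$\sum_{I\sqcup J}k_I\,\langle V_f^I,V_h^J\rangle=0.$$
The identity remains valid when the arguments $v_i$ are arbitrary fields.
\end{pr}

\bpf
Differentiate $\lambda_g\Theta^{g+1}=0$ on $\M_{g,n+2}$ at the point $(0,0,k)$ in the direction $(1,-1,0,\ldots,0)$. The result is
$$C_g(0,0,k)\sum_\Delta k_I\,[\Delta]=0,$$
where $\Delta$ separates the first two markings and $I$ indexes the weights on the side of the first. Integrate against $\Omega_{g,n+2}(f,h,v_1,\ldots,v_n)$ and apply (i). The terms with $I$ or $J$ empty have $k_I=0$. Odd classes at the node contribute nothing for reasons of degree.
\epf

Define self-adjoint operators by
$$(U_f(k)u,v)=V_f(k,-k)(u,v),\qquad (U_{f,h}(k)u,v)=V_f(0,k,-k)(h,u,v),$$
and let $\omega_f(k)=kU_f(k)$. Then $U_f(0)=f\circ$ and $U_{f,h}=U_{h,f}$. A dot will denote the derivative in the weight $k$, the fields being held fixed. Properties (ii-iv) and equation (\ref{dil}) give:
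\begin{gather}
U_\cS=1,\qquad U_\cD=L,\qquad U_{\cS,Tf}=U_f,\qquad U_{\cD,f}=\dot\omega_f,\label{basic}\\
U_{f,\gamma_a}=\partial_fU_{\gamma_a},\qquad \partial_fL=k\dot U_f.\label{deriv}
\end{gather}

For $n=2$, Proposition 1 says $[U_f,U_h]=0$. For $f$ even, the same proof gives this relation on the full cohomology of $X$, and also when $h$ is an odd class.

Let $G_f=\sum_i\omega_f(k_i)$ act on multilinear forms, the $i^{th}$ term acting on the $i^{th}$ argument. The operators $G_f$ commute. For $n=3$ and $n=4$, Proposition 1 reads:
\begin{gather}
G_fV_h=G_hV_f,\label{three}\\
G_fV_h-G_hV_f+\sum_{1\in I,\ |I|=2}k_I\big(\langle V_f^I,V_h^J\rangle-\langle V_h^I,V_f^J\rangle\big)=0.\label{four}
\end{gather}
Since $\omega_f$ is self-adjoint and odd in $k$, there is a Leibniz rule
\begin{equation}\label{leib}
G_f\langle V^I,V^J\rangle=\langle G_fV^I,V^J\rangle+\langle V^I,G_fV^J\rangle
\end{equation}
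for arbitrary forms $V^I$ and $V^J$.

\subsection{The trace formula}

\begin{pr}\label{trace}
For $g\ge2$, $\ F_g=\dfrac{|B_{2g}|}{4g}\,\Str L_{g-1}$.
\end{pr}

\bpf
Pixton's formula [JPPZ, Theorem 1] expresses $(-2)^g\lambda_g$ as the constant term in $N$ of the degree $g$ part of
$$\sum_{\Gamma,w}\frac{N^{-h^1(\Gamma)}}{|\mathrm{Aut}\,\Gamma|}\ \iota_{\Gamma*}\prod_{\text{edges}}\frac{1-e^{-ww'(\psi+\psi')}}{\psi+\psi'}.$$
The sum is over stable graphs with weightings modulo $N$, and $w,w'\in\{0,\ldots,N-1\}$ are the weights of the two halves of an edge.

Separating edges have weight $0$, and $\lambda_{g-1}$ kills the graphs with $h^1(\Gamma)\ge2$. Only the graphs which are cycles remain. On a cycle, every edge has $ww'=w(N-w)$ for a single $w$. The constant term of $N^{-1}\sum_{w<N}(w(N-w))^g$ is $(-1)^gB_{2g}$. Hence,
$$\lambda_g\lambda_{g-1}=2^{-g}B_{2g}\,\lambda_{g-1}\cdot[s^g]\,\Phi(s),\qquad
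\Phi(s)=\sum_{\text{cycles}}\frac{\iota_{\Gamma*}}{|\mathrm{Aut}\,\Gamma|}\prod\frac{1-e^{-s(\psi+\psi')}}{\psi+\psi'}.$$
Differentiation in $s$ selects an edge, and cutting that edge leaves a chain. With $\iota:\M_{g-1,2}\to\M_g$, we find $\Phi'(s)=\frac12\iota_*e^{-2s\Theta(1,-1)}$. Therefore,
$$\lambda_g\lambda_{g-1}=\frac{|B_{2g}|}{4g}\ \iota_*C_{g-1}(1,-1).$$
The Proposition now follows from (i).
\epf

\section{\bf Spectral equations}

\subsection{Characters}
Let $A$ be the commutative $K[[k]]$-algebra generated by the operators $U_f$, $f\in\XX$, on $H^*(X)\otimes K[[k]]$. Since $U_v(0)e=v$, the vectors $U_ve$ with $v\in H^*(X)$ span this module. As $A$ commutes with all $U_v$, an element of $A$ which kills $e$ is zero. Hence, the operators $U_{\gamma_a}$ form a basis of $A$, and $H[[k]]$ is a free $A$-module generated by $e$. In particular,
$$L=U_w,\qquad w=\sum w^a\gamma_a\in k^2H[[k]].$$
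The idempotents $e_i$ lift uniquely to idempotents $P_i\in A$, which are even in $k$. Let $A_i=P_iA$.

We will often use the following fact about a commutative algebra of matrices whose eigenvalues lie in the ground field. Let $b$ belong to a local factor with character $a\mapsto\bar a$, and let $m$ be the rank of the idempotent of the factor. For every derivation $\partial$ of the field,
\begin{equation}\label{tr}
\Tr(b\,\partial a)=m\,\bar b\,\partial\bar a .
\end{equation}
Indeed, a change of basis alters $\partial a$ by a commutator with $a$, which does not affect the trace. In a triangular basis, the formula is clear.

\begin{pr}\label{char}
The algebra $A_i$ has a single character $a\mapsto\bar a$ over the algebraic closure of $K((k))$. It takes values in $K[[k]]$, and
\begin{equation}\label{flow}
k\,\dot{\bar U}_f=\partial_f\bar L.
\end{equation}
\end{pr}

\bpf
The characters take values in Puiseux series. By (\ref{deriv}) and (\ref{tr}), each of them satisfies (\ref{flow}). Let $b_a$ be the difference of the values of two characters of $A_i$ on $U_{\gamma_a}$. Then
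$$k\,\dot b_a=\partial_{\gamma_a}\sum_c w^cb_c.$$
The two characters agree at $k=0$. If they are distinct, the least order $\nu$ of the $b_a$ is finite and positive. For some $a$, the left side has order $\nu$, while the right side has order at least $\nu+2$. So the character is unique. It is then the normalized trace.
\epf

The series $\bar U_f$ are even in $k$, and $\bar U_f(0)=\alpha_i(f)$.

For the rest of Section 2 and in Sections 3.1--3.3, fix a factor $A_i$ on which
$$\bar L=ck^r+\cdots,\qquad c\ne0.$$
The order $r$ is even and at least $2$. Our goal is to prove $r=2$. Write $P=P_i$.

The field $h=\cD-w(k)$, which depends upon $k$ as a parameter, satisfies $U_h(k)=0$. By (\ref{flow}), $\bar U_{\gamma_a}(k)-\bar U_{\gamma_a}(0)$ has order at least $r$. For a second variable $l$, we conclude
\begin{equation}\label{hh}
\bar U_h(l)=c\,(l^r-k^r)+\text{terms of higher degree in $k,l$}.
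\end{equation}
Moreover, $\dot\omega_h(k)=kU_{\dot w}(k)$ lies in $A$, and its character is $crk^r+\cdots$.

\subsection{The three-point relation}
A trilinear form with weights $k_1+k_2+k_3=0$ has {\em type} $(i,i,j)$ if it is unchanged when $P_i(k_1)$, $P_i(k_2)$, and $P_j(k_3)$ are applied to its arguments. On such forms, $G_f$ is the sum of a scalar $\bar G_f\in K[[k_1,k_2]]$ and a nilpotent operator. So $G_f$ is invertible wherever $\bar G_f$ is.

If $j=i$, then $\bar G_\cD=c\sum k_a^{r+1}+\cdots$ is nonzero. If $j\ne i$, then $\bar G_{e_j}$ is the product of $k_3$ and a unit. By (\ref{three}), there is a unique form $W$ over the fraction field of $K[[k_1,k_2]]$, with components of the types $(i,i,j)$, satisfying
\begin{equation}\label{W}
(G_fW)(v_1,v_2,v_3)=V_f(Pv_1,Pv_2,v_3)\qquad\text{for all $f$}.
\end{equation}
The form $W$ is odd in the weights. A component of $W$ can have a pole only along a curve on which all the corresponding $\bar G_f$ vanish.

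\begin{lm}\label{simple}
The form $W$ has at most a simple pole along $k_3=0$. The components with $j\ne i$ have no other poles. The component with $j=i$ has at most simple poles along $k_1=0$ and $k_2=0$.
\end{lm}

\bpf
Let $f$ be a field with coefficients in $K[[k_1]]$ for which $U_f(k_1)P=0$. On forms of type $(i,i,j)$, the operator $G_f$ is divisible by $k_3$. The scalar part of the quotient at $k_3=0$ is
$$\alpha_j(f)-\dot{\ob}_f(k_1).$$
If this series is nonzero, then $k_3W$ is regular along $k_3=0$.

For $j=i$, take $f=h$ with $k=k_1$. The series is $-(r+1)ck_1^r+\cdots$ by (\ref{hh}). For $j\ne i$, take $f\in H[[k_1]]$ with $U_f(k_1)=P_j(k_1)$. The series then has constant term $1$.

The second assertion follows from the form of $\bar G_{e_j}$. The third follows by symmetry.
\epf

\subsection{Lowering descendents}
Let $F=K((k))$, and let $\cA=A_i\otimes F$. The local algebra $\cA$ acts on the free rank $1$ module $P(H\otimes F)$. Within $\cA$, we write $\omega_f$ for $P\omega_f$.

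\begin{pr}\label{lower}
There is a continuous $K$-linear derivation
$$\nabla:\cA\to\mathrm{End}_F\,P(H\otimes F)$$
satisfying $\nabla\omega_{Tf}=\omega_f$ for all $f\in\XX$.
\end{pr}

\bpf
Take the weights $(k,-k-\eta,\eta)$. For $u\in H$, view $W(\cdot,\cdot,u)$ as an operator. By Lemma 1, it has an expansion $W_{-1}(u)\eta^{-1}+W_0(u)+\cdots$. The coefficient of $\eta^{-1}$ in (\ref{W}) shows that $W_{-1}(u)$ commutes with every $\omega_f$. Hence, $W_{-1}(u)\in\cA$. The constant coefficient is
\begin{equation}\label{prim}
PU_{f,u}P=[W_0(u),\omega_f]-\dot\omega_fW_{-1}(u)+W_{-1}(f\circ u).
\end{equation}

Next, apply Proposition 1 with the same weights to $f$ and $h=\cD-w(k)$, the third argument being a field $Tf'$. Let $N_f$ be the operator corresponding to $V_f(\cdot,\cdot,Tf')$. The terms in which the third argument is split off have order $\eta^3$, as $(Tf')\circ=0$. Modulo $\eta^2$, we obtain
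$$N_h\,\omega_f(k)-\omega_f(k+\eta)N_h=-\omega_h(k+\eta)N_f.$$
If $N'$ is the coefficient of $\eta$ in $N_h$, then
\begin{equation}\label{desc}
\dot\omega_h\,U_{f,Tf'}=\dot\omega_f\,U_{h,Tf'}-[N',\omega_f].
\end{equation}
For $f=\cS$, equations (\ref{basic}) and (\ref{desc}) give
\begin{equation}\label{hT}
U_{h,Tf'}=\dot\omega_h\,U_{f'}.
\end{equation}
On the other hand, $U_{h,Tf'}=\dot\omega_{Tf'}-U_{Tf',w}$ by (\ref{basic}), and the last term is computed by (\ref{prim}). Since $\dot\omega_h$ is invertible in $\cA$, the required map is
$$\nabla a=k\,\dot\omega_h^{-1}\Big(P\dot a\,\big(P+W_{-1}(w)\big)-[PW_0(w)P,a]\Big).$$
It is a derivation because $\dot\omega_h$ and $W_{-1}(w)$ commute with $\cA$.
\epf

Take the trace of $\nabla\omega_{Tf}=\omega_f$. By (\ref{tr}), $\ob_f$ is the product of $\dot{\ob}_{Tf}$ and a series independent of $f$. The case $f=\cS$ identifies this series. Define
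$$x(k)=\int_0^k\frac{d\ob_\cD}{k}=\frac{r+1}{r}\,ck^r+\cdots.$$
Then, for all $f$,
\begin{equation}\label{contact}
d\ob_{Tf}=\ob_f\,dx.
\end{equation}
Starting from $\ob_\cS=k$, we find
\begin{equation}\label{lead}
\ob_{T^j\cS}=c_jk^{jr+1}+\cdots,\qquad c_0=1,\qquad c_{j}=\frac{(r+1)c}{jr+1}\,c_{j-1}.
\end{equation}

\section{\bf Vanishing via resonances}

\subsection{Resonant curves}
An irreducible curve in $\mathrm{Spec}\,K[[k_1,k_2]]$, other than the three lines $k_a=0$, is {\em resonant} if
$$\ob_f(k_1)+\ob_f(k_2)+\ob_f(k_3)$$
vanishes on it for every $f$. The poles of $W$ not covered by Lemma 1 lie on resonant curves.

\begin{lm}\label{res}
There are at most two resonant curves, and there are none unless $3$ divides $r$. Each is nonsingular and tangent to a line $k_2=\zeta k_1$, where $\zeta$ is a primitive cube root of unity.
\end{lm}

\bpf
Parametrize a resonant curve by $s$, and denote $d/ds$ by a prime. Let $p_a$ be the functional $f\mapsto\ob_f(k_a(s))$, and let $x_a=x(k_a(s))$. The functionals are nonzero, since $p_a(\cS)=k_a$. By (\ref{contact}), $(p_aT)'=x_a'p_a$. Hence,
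$$\sum p_a=0,\qquad\sum x_a'p_a=0.$$
Suppose the $x_a'$ are not all equal. The three functionals are then proportional. From $p_a=\rho\,p_b$, we obtain
$$\rho\,(x_a'-x_b')\,p_b=\rho'\,p_bT.$$
By (\ref{lead}), the ratio $p_b(T^{j+1}\cS)/p_b(T^j\cS)$ depends upon $j$. So $p_b$ and $p_bT$ are independent, and $x_a'=x_b'$ after all.

We conclude $x_1=x_2=x_3$. The ratios $k_2/k_1$ and $k_3/k_1$ therefore tend to $r^{th}$ roots of unity with sum $-1$. These must be the two primitive cube roots of unity. Finally, $x(k_1)=x(k_2)$ consists of $r$ nonsingular branches with distinct tangents.
\epf

\subsection{Separation of points}
Let $\Xi$ be the $F$-vector space of continuous $K$-linear maps $\theta:\cA\to F$ satisfying
$$\theta(ab)=\bar a\,\theta(b)+\bar b\,\theta(a).$$
Such a map is determined by its values on $k=\omega_\cS$ and on the $\omega_{\gamma_a}$.

\begin{lm}\label{gen}
If $\theta\in\Xi$ kills $\omega_{Tf}$ for every $f$, then $\theta=0$.
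\end{lm}

\bpf
Let $m=\dim_F\cA$ and $N=mr+1$. By (\ref{lead}), $\omega_{T^m\cS}$ has an $N^{th}$ root $\sigma\in\cA$, and $\bar\sigma$ has order $1$. The subfield $K((\sigma))\subset\cA$ maps isomorphically onto the residue field $F$. So $\cA$ has dimension $m$ over $K((\sigma))$.

Let $Q_j$ be the $K((\sigma))$-subalgebra generated by the $\omega_f$ with $f\in T^j\XX$. Two consecutive members of the chain
$$Q_0\supset Q_1\supset\cdots\supset Q_m$$
must coincide.

The linear equation
$$\sum_{a+b=N-1}\sigma^a(\nabla\sigma)\sigma^b=\omega_{T^{m-1}\cS}$$
determines $\nabla\sigma$, since the operator on the left is $N\bar\sigma^{N-1}$ plus a nilpotent. Thus $\nabla\sigma=N^{-1}\sigma^{1-N}\omega_{T^{m-1}\cS}$. By continuity, $\nabla$ maps $K((\sigma))$ into $Q_{m-1}$. Proposition 4 now gives $\nabla Q_{j+1}\subset Q_j$ for $j<m$.

If $Q_j=Q_{j+1}$ with $0<j<m$, then $Q_j$ is stable under $\nabla$. It therefore contains the generators of $Q_{j-1}$. Descending in $j$, we find $Q_0=Q_1$. The map $\theta$ kills $\sigma$ and hence $Q_1$. So $\theta$ kills every $\omega_f$.
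\epf

Denote by $A_i(l)$ the base change of $A_i$ by the substitution $k\mapsto l$.

\begin{lm}\label{diag}
Let $F'$ be a field containing $K[[k_1,k_2]]$. In the $F'[[\eta]]$-algebra
$$A_i(k_1)\otimes A_i(k_2)\otimes A_i(k_1+\eta)\otimes A_i(k_2-\eta),$$
the ideal generated by the elements
$$\omega_f(k_1)+\omega_f(k_2)-\omega_f(k_1+\eta)-\omega_f(k_2-\eta)$$
contains $\eta$. Here, the four terms lie in the four respective factors.
\end{lm}

\bpf
Consider the complete local algebra
$$O=A_i(k_1+\eta_1)\otimes A_i(k_2+\eta_2)$$
over $F'[[\eta_1,\eta_2]]$. We claim $O$ is topologically generated over $F'$ by the sums $\omega_f(k_1+\eta_1)+\omega_f(k_2+\eta_2)$. The claim implies the Lemma. Indeed, the substitutions $(\eta_1,\eta_2)=(0,0)$ and $(\eta,-\eta)$ map $O$ to the first two and to the last two factors. Modulo the ideal, these homomorphisms agree on the generators and hence on $\eta_1$.

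The tangent space of $O$ is the sum of the base changes of $\Xi$ by $k\mapsto k_1$ and $k\mapsto k_2$. We must show that a tangent vector $(\theta_1,\theta_2)$ with
$$\ell(f):=\theta_1(\omega_f)=-\theta_2(\omega_f)\qquad\text{for all $f$}$$
is zero. This is a rank condition on a matrix over the fraction field of $K[[k_1,k_2]]$. We may therefore take $F'=K((k_1))((k_2))$.

Suppose the vector is nonzero. Let $\nu$ be the least order in $k_2$ among $\ell(\cS)$ and the $\ell(\gamma_a)$. For $f\in T\XX$, we have $\omega_f=\sum b^a\omega_{\gamma_a}$ with $b^a\in k^2K[[k]]$. Hence,
$$\ell(f)=\sum b^a(k_2)\,\ell(\gamma_a)+\ell(\cS)\sum\dot b^a(k_2)\,\ob_{\gamma_a}(k_2)$$
has order at least $\nu+2$. The coefficient of $k_2^\nu$ in $\theta_1$ is then a nonzero element of $\Xi$ which kills $\omega_f$ for all $f\in T\XX$. This contradicts Lemma 3.
\epf

\subsection{The four-point relation}
By means of the pairing, view the component of $W$ of type $(i,i,i)$ as a bilinear map $W(u,v)$ with values in the image of $P(k_3)$. On this image, let $\phi$ be the linear form defined by $\phi(ae)=\bar a$ for $a\in A_i$. Define
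$$\overline W(k_1,k_2)=\phi\big(W(e,e)\big).$$

\begin{pr}\label{pole}
The function $\overline W$ has at most a simple pole along a resonant curve.
\end{pr}

\bpf
Consider the quadrilinear form
$$M_f=V_f+\sum_{1\in I,\ |I|=2}k_I\,\langle W^I,V_f^J\rangle,$$
with $P$ applied to all four arguments. Equations (\ref{three}--\ref{leib}) and (\ref{W}) imply
\begin{equation}\label{MM}
G_fM_h=G_hM_f
\end{equation}
for all fields $f$ and $h$.

Parametrize the resonant curve by $(s,\kappa(s))$, where $\kappa=\zeta s+\cdots$. Let $\FF=K((s))$ and $p=s+\kappa$. Substitute
$$k_1=s+s\ep,\quad k_2=\kappa-s\ep,\quad k_3=-s-s\ep',\quad k_4=-\kappa+s\ep',$$
and work over $\FF[[\ep,\ep']]$. Since $\zeta\ne-1$, the map $K[[k_1,k_2]]\to\FF[[\ep]]$ is injective and sends the equation of the curve to a uniformizer.

We first find the poles of $M_f$, using Lemmas 1 and 2. The pair $(k_1,k_4)$ has initial direction $(1,-\zeta)$, which is tangent to no polar curve of $W$. So the term $I=\{1,4\}$ is regular. The pair $(k_1,k_3)$ has initial direction $(1,-1)$. The only pole of $W^{\{1,3\}}$ is the simple pole along $k_1+k_3=0$, which is cancelled by the factor $k_I$. In the term $I=\{1,2\}$, the components with $j\ne i$ are regular. Let $W$ and $W'$ now denote the components of type $(i,i,i)$ for $\{1,2\}$ and $\{3,4\}$. Then
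$$M_f=p\,\langle W,V_f^{\{3,4\}}\rangle+\text{regular}.$$
Here, $W$ is a Laurent series in $\ep$, and $W'=-W|_{\ep=\ep'}$.

Next, we show that the scalars $\bar G_f/(\ep-\ep')$ have no common factor. Let $f=T^j\cS$ and $N=jr+1$. Modulo $s$, the series $(\ob_f(k_1)+\ob_f(k_2))/(c_js^N)$ equals
$$(1+\ep)^N+(\zeta-\ep)^N=1+\zeta+\binom N2(1+\zeta^{-1})\ep^2+\binom N3(1-\zeta^{-2})\ep^3+\cdots.$$
Two combinations of the cases $j=1$ and $j=2$ have lowest nonconstant terms $\ep^2$ and $\ep^3$. The corresponding series $\bar G_f/(\ep-\ep')\in K[[s,\ep,\ep']]$ have initial forms $\ep+\ep'$ and $\ep^2+\ep\ep'+\ep'^2$ modulo $s$. The quotient by these two series is finite over $K[[s]]$. Their ideal thus contains a monic polynomial in $\ep$ and one in $\ep'$. So they have no common factor in $\FF[[\ep,\ep']]$.

By (\ref{MM}), there is a form $Z$ over the fraction field with $G_fZ=M_f$ for all $f$. Along each prime divisor other than $\ep=\ep'$, some $G_f$ is invertible. Along $\ep=\ep'$, Lemma 4 with $F'=\FF((\ep))$ shows that $Z$ has at most a simple pole. Therefore, $(\ep-\ep')Z$ has poles only along $\ep=0$. By (\ref{leib}),
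$$G_f\big(Z-p\langle W,W'\rangle\big)=-p\,\langle V_f^{\{1,2\}},W'\rangle+\text{regular}.$$
By the same argument, $(\ep-\ep')(Z-p\langle W,W'\rangle)$ has poles only along $\ep'=0$. Subtracting, we see that $(\ep-\ep')\langle W,W'\rangle$ contains no monomial in which both exponents are negative.

For $u\in H\otimes H\otimes\FF$, let $J_a(u)$ be the coefficient of $\ep^{-a}$ in $W(u)$. It lies in the free rank $1$ module $E=P(p)(H\otimes\FF)$ over the local algebra $A_i(p)$. We have proven
\begin{equation}\label{hankel}
\big(J_{a+1}(u),J_b(u')\big)=\big(J_a(u),J_{b+1}(u')\big)\qquad(a,b\ge1).
\end{equation}
Expand $\omega_f(k_1)\otimes1+1\otimes\omega_f(k_2)=\sum_l D_{f,l}\,\ep^l$. The regularity of $G_fW$ yields
\begin{equation}\label{module}
\omega_f(p)\,J_a(u)=\sum_{l\ge0}J_{a+l}(D_{f,l}u)\qquad(a\ge1).
\end{equation}
Hence, the vectors $J_a(u)$ with $a\ge1$ span a submodule of $E$. If the submodule is proper, it is killed by $\phi$, and $\overline W$ has no pole.

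Otherwise, the vectors span $E$. The pairing on $E$ is nondegenerate. By (\ref{hankel}), the rule $J_a(u)\mapsto J_{a+1}(u)$ is a well-defined endomorphism of $E$. It is nilpotent, and it commutes with $A_i(p)$ by (\ref{module}). So it is multiplication by a nilpotent element of $A_i(p)$. Therefore, $\phi(J_a(u))=0$ for $a\ge2$.
\epf

\subsection{Proof of Theorem 3}
Let $A_i$ be a factor with $\bar L=ck^r+\cdots$ nonzero. The line $k_1=k_2=k$ is not a polar curve of $W$. Restrict (\ref{W}) to this line, and take the field $h=\cD-w(k)$. The operator $\omega_h(k)$ vanishes, so $G_h$ acts only on the third argument. At $k=0$, we have $V_h(u,v,v')=(u\circ v,v')$. Applying $\phi$, we find
$$-\ob_h(2k)\,\overline W(k,k)=1+O(k).$$
By (\ref{hh}), $\overline W(k,k)$ has a pole of order exactly $r+1$.

By Lemmas 1 and 2 and Proposition 5, $\overline W$ becomes a power series after multiplication by $k_1k_2k_3$ and the equations of at most two resonant curves. Each of these factors vanishes to first order on the line. Hence, $r+1\le5$. As $r$ is even, it is not divisible by $3$. There are then no resonant curves, and $r+1\le3$. We have proven $r=2$.

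It remains to examine genus $1$. On $\M_{1,2}$, the class $C_1(1,-1)$ is the product of $\lambda_1$ and the divisor of reducible curves. By (i),
\begin{equation}\label{one}
(L_1u,v)=\frac1{24}\Str(u\circ v\circ),
\end{equation}
where the supertrace is taken on $H^*(X)$. So $L_1$ kills every nilpotent element of $H$. Since $r=2$, the operator $L_1$ is invertible on the $i^{th}$ factor of $H$. The factor is therefore simple.

Conversely, let the $i^{th}$ factor be simple. The product of two odd classes fixed by $e_i$ is a nilpotent multiple of $e_i$ and so vanishes. Since $(u,v)=(u\circ v,e)$ is nondegenerate on such classes, there are none. Thus $P_i$ has rank $1$ on the full cohomology. By (\ref{one}),
$$\bar L=\frac{k^2}{12(e_i,e_i)}+O(k^4).$$
On all the other factors, $\bar L=0$ and $L$ is nilpotent. \qed

\section{\bf Residues and Theorems 1--2}

\subsection{The formal solution}
Fix a simple factor. Then $x=k^2/(8(e_i,e_i))+\cdots$ is an even series in $k$. Write $x=\xi^2/2$, with $k=2\sqrt{(e_i,e_i)}\,\xi+\cdots$. Define $Y=\sum Y_jz^j$ by the expansion
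$$\ob_f=2\sum_{j\ge0}Y_j(f)\,\frac{\xi^{2j+1}}{(2j+1)!!}.$$

\begin{pr}\label{formal}
The map $Y$ is the unique solution of {\em (\ref{Y1}--\ref{Y3})}.
\end{pr}

\bpf
The operator $d/dx$ sends $\xi^{2j+1}/(2j+1)!!$ to $\xi^{2j-1}/(2j-1)!!$. So (\ref{Y1}) follows from (\ref{contact}) and $\ob_f=\alpha_i(f)k+\cdots$.

Define a linear function $I$ on $\XX$ by $I(u)=-\overline{W_{-1}(u)}$ for $u\in H$ and $I(Tf)=\bar U_f$. Take the traces of (\ref{prim}) and (\ref{desc}) against $P$, and use (\ref{hT}). For all fields $f$ and $f'$, we find
$$\Tr(PU_{f',f})=I(f)\,\dot{\ob}_{f'}-I(f'\circ f),$$
where the product $\circ$ is extended by zero on $T\XX$. The case $f'=\cD$ gives $kI(f)=d\ob_f/dx$. By (\ref{deriv}), the case $f'=\gamma_a$ then reads
$$\partial_f\ob_{\gamma_a}=\dot{\ob}_f\,\frac{d\ob_{\gamma_a}}{dx}-\frac{d\ob_{f\circ\gamma_a}}{dx}.$$
Here, $\partial_f$ is taken at fixed $k$. Equation (\ref{flow}) and $\dot x=\dot{\bar L}+\bar L/k$ yield $\partial_fx=\dot{\ob}_f-\alpha_i(f)$. The derivative of $\ob_{\gamma_a}$ along $f$ at fixed $x$ is therefore
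$$\frac d{dx}\big(\alpha_i(f)\,\ob_{\gamma_a}-\ob_{f\circ\gamma_a}\big).$$
This is (\ref{Y2}).

By the dimension constraint and the divisor equation, the genus $g$ part of $(U_{\gamma_a}\gamma_b,\gamma_c)$ is an eigenvector of $\partial_\cE$ with eigenvalue
$$g(d-1)+d_a+d_b+d_c-d.$$
The same holds for $(L\gamma_b,\gamma_c)$ with $d_a$ replaced by $1$. By (\ref{tr}), the derivation $\partial_\cE+\frac{1-d}2\,k\,\frac{d}{dk}$ acts on $\bar U_{\gamma_a}$ by $d_a$ and on $\bar L$ by $1$. It then acts on $\xi$ by $1/2$ and on $Y_j(\gamma_a)$ by $d_a-d/2-j$. This is (\ref{Y3}).

Finally, suppose two solutions first differ in the coefficient of $z^j$, where $j\ge1$. By (\ref{Y1}), they differ there on $H$. By (\ref{Y2}), the difference is a common eigenvector of the transposed multiplications with eigenvalue $\alpha_i$. So it equals $bY_0$ with $b\in K$. The right side of (\ref{Y2}) vanishes when $\gamma_a$ is replaced by $e_i$. Thus the covectors $\partial_fY_0$ and $\partial_f(bY_0)$ both vanish on $e_i$, and $\partial_fb=0$ for all $f$. But $\partial_\cE b=-jb$ by (\ref{Y3}). Hence, $b=0$.
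\epf

\subsection{Proof of Theorem 2}
By Proposition 2 and Theorem 3,
$$F_g=\frac{|B_{2g}|}{4g(2g-2)}\sum_{i\ \mathrm{simple}}[k^{2g-2}]\,\bar L.$$
Since $\dot x=\dot{\bar L}+\bar L/k$,
$$(2g-1)\,[k^{2g-2}]\,\bar L=\operatorname*{Res}_{k=0}\frac{dx}{k^{2g-2}}.$$
By Proposition 6, $k=\ob_\cS=2y_i(\xi)$, while $dx=\xi\,d\xi$. Changing the variable in the residue yields the formula. \qed

\subsection{Proof of Theorem 1}
The genus $0$ descendent invariants are determined by the genus $0$ Gromov-Witten invariants [KM]. Equations (\ref{Y1}--\ref{Y3}) involve only these and the classical data. So Theorem 2 determines $F_g$.

Additional $\lambda$ classes are treated as follows. By Mumford's formula [Mu], a monomial in the $\lambda$ classes is a polynomial in the $\kappa$ classes modulo boundary terms. The boundary terms are killed by $\lambda_g\lambda_{g-1}$. A polynomial in the $\kappa$ classes is a combination of push-forwards of monomials $\psi_1^{j_1}\cdots\psi_n^{j_n}$ with positive exponents. By (\ref{dil}), the generating series of (\ref{int}) is then a combination of the integrals
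$$\int_{\M_{g,n}}\lambda_g\lambda_{g-1}\,\Omega_{g,n}(T^{j_1}\cS,\ldots,T^{j_n}\cS).$$
Each is the tensor of $n^{th}$ derivatives of $F_g$ evaluated on fields defined in genus $0$.

Classes $\beta$ which differ by torsion have so far been summed together. To separate them, multiply each virtual class by $\chi(\beta)$ for a character $\chi$ of $H_2(X,\mathbb{Z})$. The entire argument applies to the twisted theory, and $\chi$ may be varied. \qed

\end{document}
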